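\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Diff}{\mathrm{Diff}}

\begin{document}

\title{Flip of the conifold in symplectic geometry and mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the symplectic mapping class group of a smooth projective variety, with an integral K\"ahler form, need not be finitely generated. The product of a line and a cubic surface is an example, and there are toric examples in every complex dimension at least three. The mapping classes come from a circle reduction of the deformed conifold, and they are distinguished by the associativity of the quantum product.
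\end{abstract}

\maketitle

\section{Introduction}

Monodromy is the basic source of symplectomorphisms of a projective manifold. A family of polarized manifolds with fiber $(M,\omega)$ gives a homomorphism from the fundamental group of its base to the symplectic mapping class group $\pi_0\Symp(M,\omega)$, and a loop around a nodal fiber goes to a Dehn twist. How the two groups compare is a long-standing question, see \cite{Don,Sei08}, and \cite{KSW} for recent work.

The fundamental group of an algebraic variety is finitely generated. By Sullivan \cite{Sul}, so is the smooth mapping class group of a closed simply connected manifold of dimension at least six. It is natural to ask whether $\pi_0\Symp(M,\omega)$ is finitely generated when $M$ is projective and $[\omega]$ is a polarization. In this paper we answer this question in the negative.

Infinite generation is known in other settings. Sheridan--Smith \cite{SS} found K3 surfaces with irrational K\"ahler classes whose symplectic Torelli groups are infinitely generated. Smirnov \cite{Sm1} extended this to many more classes, including integral ones. For an integral class the relevant roots form finitely many orbits under monodromy, so his result concerns the Torelli subgroup and not the whole group. He proved infinite generation of the whole group for blow-ups of tori with certain irrational classes \cite{Sm2}. Keating--Smith \cite{KS} proved it for the compactly supported group of an open Stein threefold, the conifold smoothing. We know of no earlier example which is closed and has a rational symplectic class.

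A related construction appears in the work of Fan--Hong--Lau--Yau \cite{FHLY}. They turned the wall-crossing at the conifold point into a surgery on any symplectic threefold containing a chart of the deformed conifold. The surgery changes the manifold only by a symplectomorphism, and a full turn around the conifold point gives a Dehn twist. Their charts are neighborhoods of Lagrangian three-spheres, which are usually hard to find.

We consider a similar wall-crossing for a flip. Take the product of the deformed conifold with $\C$, and reduce it by a circle at level $c$. For $c<0$ the resulting family of threefolds has a node, as before. For $c>0$ it has no singular fiber, and a rational curve appears in place of the node. At the wall $c=0$ the vanishing three-sphere collapses to an isotropic two-sphere. Such two-spheres obey an $h$-principle, and so the new chart can be placed in every homotopy class with the correct area and Chern number (Section \ref{sec:twist}).

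\begin{prop}\label{prop:intro}
Let $(X,\omega)$ be a closed symplectic manifold of real dimension six, and let $B$ be a spherical homology class with $\omega(B)=0$ and $c_1(B)=-1$. Then there exists a cap of class $B$ in the sense of Definition \ref{def:cap}. Its boundary monodromy $\tau_B\in\pi_0\Symp(X,\omega)$ is smoothly isotopic to the identity.
\end{prop}

A cap is a family of almost complex structures over a disc, in which a holomorphic sphere of class $B$ appears exactly once. A relation among the $\tau_B$ would allow us to close up several caps to a fibration over a closed surface. We show that the Gromov--Witten invariants of such a fibration would violate associativity.

Let $S$ be a del Pezzo surface of degree $2\leq d\leq 6$. Put
$$X=\bP^1\times S,\qquad M=X\times\bP^m\quad(m\geq0).$$
Let $\omega$ be a K\"ahler form on $X$ with rational class, and let $\omega_M$ be the sum of $\omega$ and a positive multiple of the Fubini--Study form. We impose the following conditions.
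\begin{itemize}
\item[(H1)] There is a class $B\in H_2(X;\Z)$ with $\omega(B)=0$ and $c_1(B)=-1$.
\item[(H2)] If $m>0$, the lines in $\bP^1$ and $\bP^m$ have larger area than the smallest exceptional curve of $S$.
\end{itemize}

\begin{thm}\label{thm:main}
Assume \textup{(H1)} and \textup{(H2)}. The subgroup $G_0\subset\pi_0\Symp(M,\omega_M)$ acting trivially on $H^*(M;\Q)$ has finite index. There are infinitely many classes $B$ for which the elements $\tau_B\times\mathrm{id}$ are linearly independent in $H_1(G_0;\Z)$. In particular, neither $\pi_0\Symp(M,\omega_M)$ nor the kernel of its map to $\pi_0\Diff(M)$ is finitely generated.
\end{thm}

The conditions are easy to satisfy (Section \ref{sec:examples}).

\begin{thm}\label{thm:examples}
The symplectic mapping class group is not finitely generated in each of the following cases.
\begin{enumerate}
\item The product of $\bP^1$ and a smooth cubic surface, with the Fubini--Study form of its Segre embedding in $\bP^7$.
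\item The threefold $\bP^1\times S$, for a set of rational classes which is dense in the K\"ahler cone.
\item A toric Fano manifold with an integral K\"ahler form, in each complex dimension $n\geq3$.
\end{enumerate}
\end{thm}

Thus in these cases the monodromy of finitely many algebraic families never generates a subgroup of finite index. The phenomenon is not visible in the factors. For $d=5,6$ the symplectic mapping class group of $S$ is finite by Li--Li--Wu \cite{LLW}.

The method of perturbing the symplectic class, filling in a loop and counting curves over the filling is due to Kronheimer \cite{Kro}. Seidel \cite{Sei08} called the resulting symplectomorphisms fragile, and used the quantum product to detect squared Dehn twists in dimension four. Gromov--Witten invariants of families were applied to symplectomorphism groups by Buse \cite{Bus} and L\^e--Ono \cite{LO}, and Blaier \cite{Bla} studied a quantum Johnson homomorphism for threefolds. Our use of associativity is in the spirit of these works. It replaces the Seiberg--Witten theory of \cite{Kro,Sm1,Sm2}, which is not available in dimension six.

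\section{Review on Gromov--Witten invariants}\label{sec:GW}

In this section we list the properties of genus zero invariants that will be used. See \cite{FO,LT} for their construction. From now on cohomology has rational coefficients, except when it refers to the class of a differential form.

\subsection{The axioms}

Let $Y$ be a closed symplectic manifold of dimension $2N$ with a tame almost complex structure $J$. The space of genus zero stable maps of class $A$ with $k$ marked points carries a virtual class of real dimension $2(N-3+c_1(A)+k)$. It defines invariants $\langle a_1,\dots,a_k\rangle_A$ with the following properties.
\begin{itemize}
\item[(G1)] On an open subset consisting of regular stable maps without automorphisms, the virtual class is the fundamental class. If there are no stable maps of class $A$, the invariants vanish.
\item[(G2)] We have $\langle a,b,c\rangle_0=\int_Yabc$. For $A\neq0$, an invariant with the insertion $1$ vanishes, and $\langle\alpha,a_1,\dots,a_k\rangle_A=\alpha(A)\langle a_1,\dots,a_k\rangle_A$ for $\alpha\in H^2(Y)$.
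\item[(G3)] Let $e_i$ and $e^i$ be dual bases of $H^*(Y)$. For classes $a,b,c,d$ of even degree, the sum
$$\sum_{A_1+A_2=A}\ \sum_i\langle a,b,e_i\rangle_{A_1}\langle e^i,c,d\rangle_{A_2}$$
is symmetric in $a,b,c,d$.
\end{itemize}
For $A\neq0$ we define $\zeta_A\in H^*(Y)$ by
$$\int_Y\zeta_A\cup a=\langle a\rangle_A .$$
It is Poincar\'e dual to the cycle swept out by the curves of class $A$, and it has even degree. By (G2) and the dimension formula,
\begin{equation}\label{eq:zeta0}
\zeta_A=0\quad\text{if } N=4 \text{ and } c_1(A)\leq-2 .
\end{equation}

\subsection{Fibrations over a surface}\label{sec:fib}

Let $\pi:Y\to\Sigma$ be a fiber bundle over a closed Riemann surface, with a smooth family of almost complex structures $J_t$ on its closed fibers. Choose $J$ on $Y$ which restricts to the $J_t$ and makes $\pi$ holomorphic.

Suppose that $\kappa\in H^2(Y;\R)$, and that each $J_t$ is tamed by a symplectic form in the restriction of $\kappa$. Taming is an open convex condition, so these forms can be chosen smoothly in $t$. By Thurston's construction \cite[Section 6.1]{MS} they are the restrictions of a closed form on $Y$. Adding a large multiple of an area form of $\Sigma$ gives a symplectic form which tames $J$.

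Since $\pi$ is holomorphic, a stable map whose class has degree zero over $\Sigma$ lies in a fiber. For a sphere $u$ in the fiber over $t$, the linearized operator is triangular with respect to the vertical subbundle. Let $D_u$ be its vertical part. Then $u$ is regular in $Y$ if and only if the map
\begin{equation}\label{eq:KS}
T_t\Sigma\to\mathrm{coker}\,D_u
\end{equation}
obtained by differentiating $J_t$ is surjective. The orientation of the moduli space at $u$ depends only on the family $J_t$ and on the orientation of $\Sigma$.

\section{Review on the conifold and its circle reductions}\label{sec:model}

\subsection{The deformed conifold}

Write $u\cdot v=u_1v_1+u_2v_2$ for $u,v\in\C^2$. The deformed conifold is $Q_t=\{u\cdot v=t\}\subset\C^4$. A unitary change of coordinates turns $u\cdot v$ into a multiple of the sum of four squares. For $t>0$ this gives the standard $SO(4)$-equivariant symplectomorphism $Q_t\cong T^*S^3$, whose zero section is $\{v=\bar u\}$, see \cite{Sei03}.

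The circle action $(\lambda u,\lambda^{-1}v)$ is the diagonal of the torus action used in \cite{FHLY}. It corresponds to the cotangent lift of the Hopf action on $S^3$. The function $|u|^2-|v|^2$ vanishes on the zero section, so it is a constant multiple of the canonical moment map of the lift.

\subsection{The flip}

Let $\C^\times$ act on $(u,v,w)\in\C^2\times\C^2\times\C$ with weights $(1,-1,-1)$. Put
$$\mu=|u|^2-|v|^2-|w|^2,\qquad f=u\cdot v .$$
The function $f$ descends to each reduction $\mu^{-1}(c)/S^1$. As $c$ changes sign the reduction undergoes a flip, see \cite{GS}.

For $c<0$ the reduction is the total space of $\cO(-1)^{\oplus2}$ over $\bP^2$. On the chart $w\neq0$ the function $f$ is the conifold degeneration, and the node is its only critical point.

For $c>0$ the reduction is
$$\cU=\{u\neq0\}/\C^\times=\cO_{\bP^1}(-1)^{\oplus3}.$$
Let $C\subset\cU$ be the zero section. The reduced K\"ahler form $\Omega_c$ gives $C$ the area $\pi c$. An orbit with $u\neq0$ and $(v,w)\neq0$ meets every level of $\mu$ transversally in one circle. Hence on $\cU\setminus C$ the forms $\Omega_c$ are K\"ahler and depend smoothly on $c$ for all $c\geq0$.

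\begin{lemma}\label{lem:model}
The function $f:\cU\to\C$ has the following properties.
\begin{enumerate}
\item It is a submersion. The curve $C$ has normal bundle $\cO(-2)\oplus\cO(-1)$ in $f^{-1}(0)$, and the map \eqref{eq:KS} is an isomorphism at $C$.
\item For $t>0$, the manifold $(f^{-1}(t),\Omega_0)$ contains an isotropic sphere $C_t$ which projects diffeomorphically onto $C$. With the induced orientation, $c_1(C_t)=-1$.
\item There is a complete Liouville vector field on $(f^{-1}(t),\Omega_0)$ whose negative flow carries any compact set into any neighborhood of $C_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $u\neq0$, the derivative of $f$ in the $v$-direction is nonzero. Along $C$ it gives an exact sequence of normal bundles
$$0\to\cO(-2)\oplus\cO(-1)\to\cO(-1)^{\oplus3}\to\cO\to0 .$$
The map \eqref{eq:KS} is its connecting homomorphism. It is an isomorphism because the middle term has no cohomology. This proves (1).

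For $t>0$ the fiber is the reduction of $Q_t\times\C\cong T^*S^3\times\C$ at level zero. Let $C_t$ be the image of $S^3\times\{0\}$. It is isotropic, and the projection $[u]$ identifies it with $\bP^1$. The normal bundle of the fiber in $\cU$ is trivial, so $c_1(C_t)=c_1(\cU)(C)=2-3=-1$.

The Liouville flow $(q,p,w)\mapsto(q,e^sp,e^{s/2}w)$ of $T^*S^3\times\C$ commutes with the circle and multiplies $\mu$ by $e^s$. It therefore descends to the reduction, where it has the property in (3).
\end{proof}

\section{Twists along isotropic spheres}\label{sec:twist}

In this section $(X,\omega)$ is any closed symplectic manifold of real dimension six. We glue the family $f$ into $X$.

\subsection{Caps}

Let $\Delta=\{|t|\leq\delta\}\subset\C$. For a fiber bundle over $\Delta$ the homology groups of all fibers are canonically identified.

\begin{defn}\label{def:cap}
A cap of class $B\in H_2(X;\Z)$ is a smooth fiber bundle over $\Delta$ with fibers $X_t$ and $X_\delta=X$, together with a smooth family of almost complex structures $J_t$ on the fibers, such that the following holds.
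\begin{itemize}
\item[(C1)] For $t\neq0$, $J_t$ is tamed by a symplectic form $\omega_t$ of class $[\omega]$. These forms depend smoothly on $t$, and $\omega_\delta=\omega$.
\item[(C2)] For all sufficiently small $\epsilon>0$, every $J_t$ is tamed by a symplectic form of class $[\omega]-\epsilon c_1(X)$.
\item[(C3)] There is an embedded sphere $C\subset X_0$ of class $B$, near which the family is isomorphic to $f:\cU\to\C$ near its zero section. The class $A$ of a nonconstant $J_0$-holomorphic sphere satisfies $\omega(A)\geq0$, with equality only if the sphere covers $C$.
\end{itemize}
\end{defn}

By (C1) and Moser's theorem, the restriction of a cap to $\partial\Delta$ is a symplectic fibration with fiber $(X,\omega)$. We denote its monodromy by $\tau_B\in\pi_0\Symp(X,\omega)$. It may depend on the cap, and we fix one cap for each $B$ once and for all.

\subsection{The gluing}

\begin{prop}[Proposition \ref{prop:intro} in the Introduction]
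Every spherical class $B$ with $\omega(B)=0$ and $c_1(B)=-1$ has a cap, and $\tau_B$ is smoothly isotopic to the identity.
\end{prop}

\begin{proof}
The last assertion holds because the underlying smooth bundle extends over $\Delta$. We construct the cap in four steps.

\smallskip
\noindent\emph{Step 1. The model is made constant near its boundary.}
The function $r=|u|\,(|v|^2+|w|^2)^{1/2}$ on $\cU$ is proper and vanishes exactly on $C$. Scalar multiplication in the fibers of $\cU\to\bP^1$ preserves $f^{-1}(0)$ and is transverse to the positive levels of $r$. Hence $(f,r)$ is a submersion along $f^{-1}(0)\setminus C$.

So for small $|t|$ the sets $Z_t=f^{-1}(t)\cap\{r\leq3\}$ form a smooth bundle, whose fiber is a disc bundle over $S^2$. We fix a smooth identification of the shells $Z_t\cap\{r\geq1\}$ with $K=Z_0\cap\{r\geq1\}$ which preserves $r$. Let $I_t$ be the complex structure of $Z_t$, and let $\omega_{t,c}=\Omega_c|_{Z_t}$. On $K$ they depend smoothly on $t$ and on $c\geq0$.

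Let $\delta>0$ be small and $|t|\leq\delta$. Since $\Omega_c$ is closed, the homotopy formula along the segment from $\delta$ to $t$ gives
$$\omega_{t,c}-\omega_{\delta,c}=d\sigma_{t,c}\quad\text{on }K .$$
Here $\sigma_{t,c}$ is smooth in $(t,c)$, vanishes for $t=\delta$, and has $C^1$-norm $O(\delta)$ uniformly for $0\leq c\leq1$. Take a function $\chi(r)$ which is $0$ near $\{r\leq1\}$ and $1$ near $\{r\geq2\}$, and put
$$\tilde\omega_{t,c}=\omega_{t,c}-d(\chi\sigma_{t,c}).$$
This form equals $\omega_{t,c}$ for $r\leq1$ and $\omega_{\delta,c}$ for $r\geq2$.

Choose a smooth family $J_t$ which equals $I_t$ for $r\leq1$, equals $I_\delta$ for $r\geq2$, and is $O(\delta)$-close to $I_0$ on $K$. On $K$ the pair $(\tilde\omega_{t,c},J_t)$ is close to the K\"ahler pair $(\omega_{0,0},I_0)$. We can therefore fix $\delta$ so that $\tilde\omega_{t,c}$ tames $J_t$ on $Z_t$ for all $t\in\Delta$ and all small $c\geq0$. The only exception is along $C$ when $t=c=0$, where the form is not defined.

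\smallskip
\noindent\emph{Step 2. The fiber $Z_\delta$ is embedded in $X$.}
Let $g:S^2\to X$ represent $B$. The space of unitary $2$-frames in $\C^3$ is $2$-connected. Hence there is a complex monomorphism $TS^2\otimes\C\to g^*TX$ with isotropic real part. Moreover $g^*[\omega]=0$.

Gromov's $h$-principle states that under these two conditions $g$ is homotopic to an isotropic immersion, and to an isotropic embedding when the dimension is subcritical, as it is here \cite[3.4.2]{Gro}, \cite[Chapters 12 and 14]{EM}. So $B$ is represented by an embedded isotropic sphere.

Since $TS^2\otimes\C$ is trivial, its symplectic normal bundle has degree $c_1(B)=-1$. The same holds for $C_\delta$ by Lemma \ref{lem:model}(2). By the isotropic neighborhood theorem the two oriented spheres have symplectomorphic neighborhoods. Composing with the Liouville flow of Lemma \ref{lem:model}(3), we obtain $k>0$ and a symplectic embedding
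$$(Z_\delta,k\omega_{\delta,0})\hookrightarrow(X,\omega)$$
which takes the generator $[C]$ of $H_2(Z_\delta;\Z)$ to $B$. We identify $Z_\delta$ with its image.

\smallskip
\noindent\emph{Step 3. The family is glued in.}
Define $X_t$ by gluing $Z_t$ to $X\setminus(Z_\delta\cap\{r<2\})$ along the shell $\{2\leq r\leq3\}$. Extend $J_t$ over the rest of $X$ by a fixed $\omega$-tame structure. For $t\neq0$ let $\omega_t$ be $k\tilde\omega_{t,0}$ on $Z_t$ and $\omega$ elsewhere.

We have $H^2(Z_t,\partial Z_t)\cong H_4(Z_t)=0$. So a class in $H^2(X_t;\R)$ is determined by its restriction to the complement of $Z_t$. Thus $[\omega_t]=[\omega]$, and (C1) holds.

Let $\theta$ be a closed form of class $-c_1(X)$, and put $\epsilon=k\pi c$. The forms $\epsilon\theta$ and $k(\omega_{\delta,c}-\omega_{\delta,0})$ on $Z_\delta$ both have integral $\epsilon$ over the generator of $H_2(Z_\delta;\Z)$. Hence there is a $1$-form $\psi_c$ on $X$, of $C^1$-norm $O(c)$, such that
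$$\omega+\epsilon\theta+d\psi_c=k\omega_{\delta,c}\quad\text{on }Z_\delta .$$
Let $\omega_t^c$ be $k\tilde\omega_{t,c}$ on $Z_t$ and $\omega+\epsilon\theta+d\psi_c$ elsewhere. It has class $[\omega]-\epsilon c_1(X)$, and it tames $J_t$ for all $t$ when $c>0$ is small. This proves (C2).

\smallskip
\noindent\emph{Step 4. Curves in the central fiber.}
As $c\to0$, the forms $\omega^c_0$ converge on $X_0\setminus C$ to a form $\omega_0$ which tames $J_0$ there. Let $u$ be a nonconstant $J_0$-holomorphic sphere of class $A$. The forms $u^*\omega_0^c$ are nonnegative, so Fatou's lemma gives
$$\omega(A)=\lim_{c\to0}\int u^*\omega_0^c\ \geq\ \int_{u^{-1}(X_0\setminus C)}u^*\omega_0 .$$
The right side is positive unless $u$ maps into $C$. This proves (C3).
\end{proof}

\begin{remark}
By Section \ref{sec:model}, the same family at a level $c<0$ has one nodal fiber. In this sense $\tau_B$ is the limit at the wall of a Dehn twist along a Lagrangian three-sphere. We will not use this description.
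\end{remark}

\section{Gromov--Witten invariants of a capped fibration}\label{sec:capped}

We return to $X=\bP^1\times S$ and $M=X\times\bP^m$, and assume (H1) and (H2). Since $X$ is simply connected, each class in
$$\cB=\{B\in H_2(X;\Z):\omega(B)=0,\ c_1(B)=-1\}$$
has a cap. We multiply the caps by $\bP^m$, and write $\tau_B$ for $\tau_B\times\mathrm{id}$. We also write $\omega(A)$ for the $\omega_M$-area of $A\in H_2(M)$.

\subsection{The fiber}

Let $h$ be the hyperplane class of $\bP^m$ and let $\ell$ be the class of the factor $\bP^1$. For $B\in H_2(X)$ let $B_S$ be its projection to $H_2(S)$. The finitely many exceptional curves $E\subset S$ are regarded as classes in $X$ and in $M$. Let $a$ be their smallest area, and let $\cE$ be the set of those of area $a$.

We call a class effective if it is represented by a holomorphic genus zero stable map to the complex manifold $M$. Since $M$ is Fano, a nonzero effective class has $c_1>0$.

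\begin{lemma}\label{lem:small}
A nonzero effective class of area at most $a$ lies in $\cE$, or else $m=0$ and it is a positive multiple of $\ell$.
\end{lemma}

\begin{proof}
The cone of curves of $S$ is spanned by the exceptional curves, and these are the only curves of anticanonical degree one since $d\geq2$ \cite[Chapter 8]{Dol}. So an effective class on $S$ of anticanonical degree $j$ has area at least $ja$, and it is exceptional if $j=1$. This settles the classes with nonzero projection to $S$. For the others use (H2).
\end{proof}

\begin{lemma}\label{lem:index}
The subgroup $G_0$ has finite index in $\pi_0\Symp(M,\omega_M)$.
\end{lemma}

\begin{proof}
All of $H^2(M)$ is of type $(1,1)$. By the Hodge index theorem, the form $\int_M\alpha\beta\,\omega_M^{m+1}$ is positive on $[\omega_M]$ and negative definite on its orthogonal complement. Symplectomorphisms preserve this form, the class $[\omega_M]$ and the integral lattice. So they act on $H^2(M)$ through a finite group. Finally, $H^2(M)$ generates the cohomology ring.
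\end{proof}

\subsection{Closing up a relation}\label{sec:closing}

Suppose that there is a relation
\begin{equation}\label{eq:relation}
\sum_{B\in\cS}n_B[\tau_B]=0\quad\text{in }H_1(G_0;\Z),
\end{equation}
where $\cS\subset\cB$ is finite and nonempty, and all $n_B\neq0$.

Then $\prod\tau_B^{n_B}$ is a product of commutators in $G_0$. Hence there is a compact connected oriented surface $\Sigma^\circ$ and a homomorphism $\pi_1(\Sigma^\circ)\to G_0$ with the following boundary. For each $B\in\cS$ there are $|n_B|$ boundary circles, each with monodromy $\tau_B^{-1}$ if $n_B>0$ and $\tau_B$ if $n_B<0$.

Since $\Sigma^\circ$ retracts to a graph, the homomorphism is the monodromy of a symplectic fibration with fiber $(M,\omega_M)$. Attach a copy of the cap of class $B$ to each of these circles. The orientation of its base disc is kept if $n_B>0$ and reversed if $n_B<0$. We obtain a bundle
$$\pi:Y\to\Sigma$$
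over a closed surface, with trivial monodromy on the cohomology of the fiber.

The cohomology of $M$ is concentrated in even degrees, so the Leray spectral sequence degenerates. Thus $H^*(Y)\cong H^*(\Sigma)\otimes H^*(M)$ additively, and $H_2(M)$ injects into $H_2(Y)$. We lift the classes of $H^2(M)$ linearly to $Y$ and denote the lifts by the same letters.

Let $F\in H^2(Y)$ be Poincar\'e dual to a fiber, and put $\mathcal I=F\cup H^*(Y)$. In even degrees, $\mathcal I$ is the kernel of restriction to a fiber. It is isotropic of half the dimension, so it is its own orthogonal complement in $H^{\mathrm{ev}}(Y)$.

The space of tame almost complex structures is contractible. So the structures $J_t$ on the caps extend over $\Sigma^\circ$ to structures tamed by the fiberwise forms. We arrange that over some open disc $\Delta_0\subset\Sigma^\circ$ the family is constant and equal to the complex manifold $M$. Take $J$ on $Y$ as in Section \ref{sec:fib}, equal to the product structure over $\Delta_0$.

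For small $\epsilon>0$, every $J_t$ is tamed by a form of class $[\omega_M]-\epsilon c_1(X)$. Over the caps this is (C2), and over $\Sigma^\circ$ it follows from compactness. Hence $Y$ has a symplectic form taming $J$, and Section \ref{sec:GW} applies with $N=m+4$. On classes in the fiber, $c_1(Y)$ agrees with $c_1(M)$.

\subsection{The invariants}

All classes $A$ below are nonzero classes in the fiber.

\begin{lemma}\label{lem:invariants}
The invariants of $Y$ have the following properties.
\begin{enumerate}
\item If $A$ is not effective, then every invariant of class $A$ with an insertion from $\mathcal I$ vanishes. In particular $\zeta_A\in\mathcal I$.
\item If $A$ is represented by a stable map to $Y$, then $\omega(A)\geq0$. If moreover $\omega(A)=0$ and $c_1(A)=-1$, then $A\in\cS$.
\item For $B\in\cS$ there is an integer $N_B\neq0$ such that, for every exceptional curve $E$ and every $\gamma\in H^2(X)$,
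\begin{align*}
\langle\zeta_B,\gamma h^m\rangle_E&=N_B\,(B_S\cdot E)\,\gamma(E),\\
\langle\zeta_E,\gamma h^m\rangle_B&=N_B\,(B_S\cdot E)\,\gamma(B).
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
The class $F$ is the pull-back of a class supported in $\Delta_0$, and the stable maps in question lie in fibers. So an invariant with an insertion from $\mathcal I$ only involves stable maps over $\Delta_0$. There are none if $A$ is not effective. This proves (1).

Away from the centers of the caps, $J_t$ is tamed by a form of class $[\omega_M]$. Together with (C3) this shows that all spheres in fibers have nonnegative area. Those of area zero cover a curve $C\times\{q\}$, with $q\in\bP^m$, at the center of a cap. A stable map of area zero is connected, so its class is a positive multiple of one $B\in\cS$. The multiple is one if $c_1=-1$. This proves (2).

The same argument shows that the unmarked moduli space of class $B\in\cS$ consists of $|n_B|$ copies of $\bP^m$. It is regular by Lemma \ref{lem:model}(1). The $|n_B|$ caps are copies of one family with one orientation of the base, so these components all carry the same sign. Let $N_B=\pm|n_B|$ be their signed number. By (G1), $\zeta_B$ is Poincar\'e dual to $N_B[C\times\bP^m]$, a cycle in a fiber.

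Over $\Delta_0$ the curves of class $E$ are the curves $\{p\}\times E\times\{q\}$. Their normal bundle in $Y$ is a sum of $\cO(-1)$ and trivial line bundles, so they are regular. They sweep out the divisor $\bP^1\times E\times\bP^m$ in each fiber. Hence $\zeta_E\in H^2(Y)$ restricts to the class of this divisor, and $\zeta_E(B)=B_S\cdot E$. Integrating over the two-pointed moduli spaces $C\times C\times\bP^m$ gives the second formula in (3).

For the first formula, note that $\zeta_B=N_BF\cup b$, where $b$ restricts on $M$ to the pull-back of the Poincar\'e dual of $B$ in $X$. So the invariant is $N_B$ times an integral over the two-pointed moduli space $\bP^1\times E\times E\times\bP^m$ of a single fiber. The class $b$ integrates to $B_S\cdot E$ over $\bP^1$ times the first copy of $E$. The class $\gamma h^m$ integrates to $\gamma(E)$ over the remaining factors.
\end{proof}

\section{Associativity and the mapping class group}\label{sec:assoc}

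\subsection{Good classes}

We say that $B\in\cB$ is \emph{good} if for every exceptional curve $E$ we have
$$B_S\cdot E\neq0\qquad\text{and}\qquad B_S\notin\Q E .$$

\begin{lemma}\label{lem:good}
There are infinitely many good classes.
\end{lemma}

\begin{proof}
Put $\rho=b_2(X)\geq5$. Since $[\omega]$ is rational, (H1) implies that $\cB$ is an affine lattice of full rank in
$$\mathbb A=\{B\in H_2(X;\Q):\omega(B)=0,\ c_1(B)=-1\}.$$
This affine space has dimension $\rho-2$ and spans the hyperplane $\ker\omega$.

The hyperplane $\{B_S\cdot E=0\}$ contains $\ell$, so it differs from $\ker\omega$. The subspace $\{B_S\in\Q E\}$ has dimension $2<\rho-1$. Hence each of them meets $\mathbb A$ in a proper affine subspace. Infinitely many lattice points lie outside any finite union of such subspaces.
\end{proof}

\subsection{The associativity equation}

\begin{prop}\label{prop:indep}
The elements $\tau_B$, for good classes $B$, are linearly independent in $H_1(G_0;\Z)$.
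\end{prop}

\begin{proof}
Suppose that \eqref{eq:relation} holds and that $\cS$ consists of good classes. Let $Y$ be the fibration of Section \ref{sec:closing}.

Choose a linear function on $H_2(X;\Q)$ which is injective on each of the finite sets $\cS$ and $\cE$. Let $B\in\cS$ and $E\in\cE$ be the points where it is largest, and put
$$D=B+E .$$
This is the only way to write $D$ as the sum of an element of $\cS$ and an element of $\cE$. We have $\omega(D)=a>0$ and $c_1(D)=0$, so $D$ is nonzero and not effective.

Choose $\gamma\in H^2(X)$ with $\gamma(D)=1$, and put $\xi=\gamma h^m\in H^*(Y)$. Let
$$H=\{\alpha\in H^2(S):\alpha(D_S)=0\}\subset H^2(M).$$
We apply (G3) in class $D$ to $\alpha,\beta,\gamma,\xi$, with $\alpha,\beta\in H$. Since $\pi$ is holomorphic, only classes in the fiber contribute. For nonzero $D_1,D_2$ with sum $D$, put
$$T(D_1,D_2)=\langle\zeta_{D_1},\xi\rangle_{D_2}.$$
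Now use (G2) and $\alpha(D)=\beta(D)=0$. The grouping $(\alpha,\beta\,|\,\gamma,\xi)$ gives
$$\langle\alpha\beta,\xi\rangle_D+\sum\alpha(D_1)\beta(D_1)\gamma(D_2)\,T(D_1,D_2),$$
and the grouping $(\alpha,\gamma\,|\,\beta,\xi)$ gives
$$\sum\alpha(D_1)\gamma(D_1)\beta(D_2)\,T(D_1,D_2).$$
These are equal. Since $\beta(D_2)=-\beta(D_1)$ and $\gamma(D_1)+\gamma(D_2)=1$, we obtain
\begin{equation}\label{eq:WDVV}
\langle\alpha\beta,\xi\rangle_D=-\sum\alpha(D_1)\beta(D_1)\,T(D_1,D_2).
\end{equation}

\smallskip
\noindent\emph{The right side.}
Suppose that $T(D_1,D_2)\neq0$. Both classes are represented by stable maps, so both have area between $0$ and $a$ by Lemma \ref{lem:invariants}(2). By Lemma \ref{lem:invariants}(1), at least one of them is effective. We apply Lemma \ref{lem:small} to that class.

Assume first that $m=0$ and that it is a positive multiple of $\ell$. Then the other class has $c_1\leq-2$. For $m=0$ we have $\xi=\gamma$, so
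$$T(D_1,D_2)=\gamma(D_2)\int_Y\zeta_{D_1}\zeta_{D_2}.$$
This vanishes by \eqref{eq:zeta0}, a contradiction.

So the effective class lies in $\cE$. The other class then has area zero and $c_1=-1$, and it lies in $\cS$ by Lemma \ref{lem:invariants}(2). By the choice of $D$ we conclude that $\{D_1,D_2\}=\{B,E\}$. Lemma \ref{lem:invariants}(3) gives
$$T(B,E)+T(E,B)=N_B\,(B_S\cdot E)\bigl(\gamma(E)+\gamma(B)\bigr)=N_B\,(B_S\cdot E).$$
On $H$ we have $\alpha(B)=-\alpha(E)$. Hence the right side of \eqref{eq:WDVV} is
$$-N_B\,(B_S\cdot E)\,\alpha(E)\beta(E).$$

\smallskip
\noindent\emph{The left side.}
Since $D$ is not effective, the linear function $\langle\,\cdot\,,\xi\rangle_D$ on $H^4(Y)$ vanishes on $\mathcal I$. So it factors through restriction to $M$. The class $\alpha\beta$ restricts to $\alpha\cdot\beta$ times the pull-back of the point class of $S$. Thus the left side is $s\,(\alpha\cdot\beta)$ for a constant $s$, and \eqref{eq:WDVV} becomes
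\begin{equation}\label{eq:rank}
s\,(\alpha\cdot\beta)=-N_B\,(B_S\cdot E)\,\alpha(E)\beta(E)\qquad(\alpha,\beta\in H).
\end{equation}

\smallskip
\noindent\emph{The contradiction.}
Since $B$ is good, $D_S=B_S+E$ is not a multiple of $E$. So $H$ is a hyperplane in $H^2(S)$ on which $\alpha\mapsto\alpha(E)$ is nonzero. Also $N_B(B_S\cdot E)\neq0$. Hence the right side of \eqref{eq:rank} is a bilinear form of rank exactly one.

On the other hand, the intersection form of $S$ is nondegenerate of rank $10-d\geq4$. Its restriction to a hyperplane has rank at least two. So the left side of \eqref{eq:rank} is either zero or of rank at least two, a contradiction.
\end{proof}

By Lemma \ref{lem:good} and Proposition \ref{prop:indep}, the group $H_1(G_0;\Z)$ has infinite rank. A subgroup of finite index in a finitely generated group is finitely generated. So by Lemma \ref{lem:index}, $\pi_0\Symp(M,\omega_M)$ is not finitely generated.

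The kernel of its map to $\pi_0\Diff(M)$ is a subgroup of $G_0$ containing all the $\tau_B$. Its image in $H_1(G_0;\Z)$ has infinite rank, so it is not finitely generated either. This proves Theorem \ref{thm:main}.

\subsection{Examples}\label{sec:examples}

\subsubsection{A line times a cubic surface}
Take $d=3$ and $m=0$. In the Segre embedding, the class $\ell$ and the exceptional curves $E$ all have degree one. So $B=E-\ell$ has $\omega(B)=0$ and $c_1(B)=1-2=-1$, and (H1) holds.

\subsubsection{A dense set of classes}
Take $m=0$, and let $\omega_0$ be any rational K\"ahler class on $X$. Choose a nonzero $U\in H_2(X;\Z)$ with $\omega_0(U)=c_1(U)=0$, and a class $\nu\in H^2(X)$ with $\nu(U)=1$. For an exceptional curve $E$ and large $j$ put
$$B_j=jU-E,\qquad \omega_j=\omega_0+\frac{\omega_0(E)}{\nu(B_j)}\,\nu .$$
Then $c_1(B_j)=-1$ and $\omega_j(B_j)=0$. The rational classes $\omega_j$ converge to $\omega_0$, so they are eventually K\"ahler, and they satisfy (H1).

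\subsubsection{Toric manifolds}
Take $d=6$, so that $M$ is a toric Fano manifold of complex dimension $m+3$. Give $S$ its anticanonical class, so that $a=1$. Give $\bP^1$ the area $3$, and give the lines of $\bP^m$ the area $2$. The resulting class is integral and (H2) holds. The class $B=\ell-3E$ shows that (H1) holds.

\smallskip
Theorem \ref{thm:main} applies in all three cases. This proves Theorem \ref{thm:examples}.

\begin{remark}
The construction needs an isotropic two-sphere with nonzero Chern number. So it gives no information about monotone symplectic forms, nor about manifolds of real dimension four.
\end{remark}

\end{document}
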